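\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\mean}{\mathbf m}
\newcommand{\Nm}{\mathrm N}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ww}{\mathfrak w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
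\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\ord}{ord}

\title[Prime tuples on affine curves]{The prime $k$-tuples conjecture for affine curves with many units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of L\^e and Kai, the prime elements on an affine curve over a finite field contain a dilated translate of every finite set. The prime $k$-tuples conjecture asks for translates with no dilation. We prove it, for each $k$, on all sufficiently small open subsets of every affine curve. The constant field is arbitrary; it may be $\F_2$. We also show that on a curve with many points at infinity the dilation in Kai's density theorem can be kept fixed up to units. The main tool is a relative Szemer\'edi theorem for a set of differences which has polylogarithmic size and no additive structure.
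\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The simplest case of our result reads as follows.

\begin{theorem}\label{thm:intro}
For every $k\ge1$ there is an integer $m$ with the following property. Let $\F_q$ be any finite field and let $h_1,\dots,h_k\in\F_q[t]$ be distinct. Then there are infinitely many coprime pairs $f,u\in\F_q[t]$ such that $u\ne0$ has no irreducible factor of degree greater than $m$ and
\[ f+uh_1,\quad f+uh_2,\quad\dots,\quad f+uh_k \]
are all irreducible.
\end{theorem}

After division by $u$, this is the prime $k$-tuples conjecture on the affine line with the points of degree at most $m$ removed.

To state the general result, call a ring $\OO$ an \emph{affine curve} if it is a Dedekind domain, finitely generated over some $\F_p$, and not a field. Let $\F_q$ be its field of constants and $\Sigma$ its set of points at infinity. The group $\OO^\times$ has rank $|\Sigma|-1$. Say that $\OO$ has the \emph{$k$-tuples property} if, for all distinct $h_1,\dots,h_k\in\OO$, there are infinitely many $\alpha\in\OO$ such that $\alpha+h_1,\dots,\alpha+h_k$ are pairwise non-associate prime elements. The conjecture of Dickson and Hardy--Littlewood predicts this whenever all residue fields of $\OO$ have more than $k$ elements.

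\begin{theorem}[Prime $k$-tuples]\label{thm:tuples}
For every $k\ge1$ there are an integer $r$ and a monic polynomial $D\in\Z[T]$ such that the following holds. If an affine curve $\OO$ has more than $r$ points at infinity and contains an element $\tau$ with $D(\tau)\in\OO^\times$, then $\OO$ has the $k$-tuples property. In particular:
\begin{enumerate}
\item every affine curve, over any finite field, has a non-empty open subset all of whose non-empty open subsets have the $k$-tuples property;
\item every affine curve with $q>\deg D$ and $|\Sigma|>r$ has the $k$-tuples property.
\end{enumerate}
\end{theorem}

We prove a lower bound of the order predicted by the Hardy--Littlewood heuristic. As in \cite{Kai}, put
\[ \|\alpha\|=\max_{v\in\Sigma}q^{-v(\alpha)\deg v},\qquad \OO_{\le N}=\{\alpha\in\OO:\|\alpha\|\le N\}, \]
and let $\Nm\alpha=|\OO/\alpha\OO|$ be the ideal norm. For multiplicatively independent $g_1,\dots,g_r\in\OO\setminus\{0\}$, which need not be units, put
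\[ U_N=\{g_1^{a_1}\cdots g_r^{a_r}:0\le a_i\le\log N\}. \]

\begin{theorem}\label{thm:main}
For every $k\ge1$ there are an integer $r$ and a finite set $\cD\subset\Z[T]$ of monic polynomials with the following property. Let $\OO$ be an affine curve and let $\tau\in\OO$ satisfy $P(\tau)\ne0$ for all $P\in\cD$. Let $g_1,\dots,g_r\in\OO$ be multiplicatively independent and let $h_1,\dots,h_k\in\OO$ be distinct. Then for all large $N$ there are
\[ \gg\frac{|U_N|\,|\OO_{\le N}|}{(\log N)^k} \]
triples $(P,u,x)\in\cD\times U_N\times\OO_{\le N}$ for which each $x+P(\tau)uh_i$ is a prime element of norm at least $N^{1/3}$. The implied constant may depend on all the data except $N$.
\end{theorem}

The hypothesis on $\tau$ holds for every non-constant $\tau$. Taking the $g_i$ to be units gives the next statement, in which no condition on $q$ or on the residue fields appears.

\begin{corollary}\label{cor:fixed}
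Let $r$ be as in Theorem \ref{thm:main} and let $\OO$ have more than $r$ points at infinity. For every $k$-element set $S\subset\OO$ there is a non-zero $d\in\OO$ such that infinitely many translates of $dS$ consist of prime elements.
\end{corollary}

If $S$ is a linear subspace, we obtain infinitely many \emph{parallel} affine subspaces of primes. There is also a density version. The upper density of a set $A$ of prime elements is the upper limit, as $N\to\infty$, of the proportion of the prime elements in $\OO_{\le N}$ that lie in $A$.

\begin{theorem}\label{thm:density}
For every $k\ge1$ and $\delta>0$ there is an integer $r$ with the following property. Let $\OO$ be an affine curve, $\tau\in\OO$ non-constant, $g_1,\dots,g_r\in\OO$ multiplicatively independent and $h_1,\dots,h_k\in\OO$ distinct. Let $A$ be a set of prime elements of upper density at least $\delta$. Then there is a non-zero $d\in\F_p[\tau]$ such that, for infinitely many $x\in\OO$,
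\[ x+duh_1,\ \dots,\ x+duh_k\in A \]
for some product $u$ of powers of $g_1,\dots,g_r$.
\end{theorem}

The starting point of this work is the line of results due to Green--Tao \cite{GT}, Tao \cite{Tao}, L\^e \cite{Le}, Kai--Mimura--Munemasa--Seki--Yoshino \cite{KMMSY} and Kai \cite{Kai}. They find prime patterns $x+dh_i$ with $d$ free to grow. In $\Z$, Tao and Ziegler \cite{TZ} reduced $d$ to a power of $\log x$; see Shao \cite{Shao} for recent exponents. For $d$ fixed, the Maynard--Tao sieve \cite{May,CHLPT} finds an unspecified subset of about $\log k$ primes among the $k$ shifts. Exact results over $\F_q[t]$ are known as $q\to\infty$ \cite{BS}, for constant shifts by the substitution method of Hall and Pollack \cite{Pol}, and for $k=2$ when $p$ is odd and $q>685090p^2$, by Sawin and Shusterman \cite{SS}. Using symmetries to turn an unspecified shift into a prescribed one goes back at least to an argument of Entin presented in \cite{CHLPT}. Table \ref{table} compares some of these results.

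\begin{table}[ht]
\begin{tabular}{l|l|l|l}
 & number of primes & dilation & constant field\\ \hline
L\^e, Kai & any & unrestricted & any\\
Maynard--Tao sieve & about $\log k$ out of $k$ & none & any\\
Sawin--Shusterman & two & none & large, odd\\
this article (small open subsets) & any & none & any
\end{tabular}
\medskip
\caption{Patterns of primes over a fixed finite field}\label{table}
\end{table}

\begin{remark}
We do not prove the $k$-tuples conjecture in $\F_q[t]$ itself, and we do not obtain an asymptotic formula. The proof is by compactness and gives no values for $r$, $m$ or $D$.
\end{remark}

\subsection{Overview of the proof}

A pattern $x+uh_i$ with $u$ a unit is, up to a unit, a translate of $\{h_i\}$. So we want a Green--Tao theorem whose dilation is a bounded scalar times a unit. There are only about $(\log N)^r$ relevant units, and the usual proofs need additive structure in the set of dilations, which the units lack. Three steps get around this.
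\begin{itemize}
\item A sequence of Cauchy--Schwarz inequalities removes arbitrary functions from an average over $x+\gamma u$, whatever the distribution of $u$ (\S\ref{sec:elim}). It uses only that translations commute, and resembles Bergelson's PET induction \cite{Ber}.
\item The dense model theorem \cite{GT,Gow,RTTV} requires a single majorant to be orthogonal to products of arbitrarily many dual functions. The first step does not give this. Instead we use a different majorant for each complexity $J$ and get a signed model $G_J$ in $L^2$. The structured part of $G_J$ turns out to be independent of $J$, and this forces it to be non-negative (\S\ref{sec:model}).
\item The sieve weights must be pseudorandom along linear forms in the random variable $u$. This is a question about multiplicative orders, settled by an argument of Romanoff's type (\S\ref{sec:diff}).
\end{itemize}
In the counting lemma of \S\ref{sec:count} we replace one function at a time, as in the densification of Conlon, Fox and Zhao \cite{CFZ}. The sieve computation of \S\ref{sec:sieve} is the standard one of \cite{Tao,Kai}. To make Theorem \ref{thm:main} uniform in the $h_i$ we condition a whole box of shifts to avoid the small primes, an idea used for a different purpose by Fox and Zhao \cite{FZ}. The outside inputs are the density Hales--Jewett theorem, the Riemann--Roch theorem and the Chebotarev theorem.

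\subsection*{Notation}

The letter $\pp$ denotes a non-zero prime ideal, and $\qq,\dd,\ww$ denote squarefree ideals. We write $\omega(\qq)$ for the number of prime factors of $\qq$, $\varphi(\qq)=|(\OO/\qq)^\times|$, and $\ord_\qq(g)$ for the order of $g$ modulo $\qq$. We put $X=|\OO_{\le N}|$. Outside \S\ref{sec:Sz}, $o(1)$ refers to $N\to\infty$ with all other data fixed, and implied constants may depend on those data. The exception is $O_t(\cdot)$, whose constant depends on $t$ alone.

\section{Choice of the differences}\label{sec:diff}

Fix an affine curve $\OO$ and multiplicatively independent $g_1,\dots,g_r\in\OO$. A non-zero $\alpha$ has $O(\log(2\|\alpha\|))$ prime factors, because $\Nm\alpha\le\|\alpha\|^{|\Sigma|}$. By Mertens' estimate, for fixed $C\ge1$ and any set $\cQ$ of at most $M$ primes,
\begin{equation}\label{eq:mertens}
\prod_{\pp\in\cQ}\Bigl(1+\frac C{\Nm\pp}\Bigr)\ll(\log 2M)^C .
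\end{equation}
Let $g$ be one of the $g_i$ and let $E,B\ge1$ be integers. If $\qq$ is coprime to $g$ and $\ord_\qq(g^E)\le B$, then $\qq$ divides $\prod_{e\le B}(g^{Ee}-1)$, which has $O(EB^2)$ prime factors. So the sum of $C^{\omega(\qq)}/\Nm\qq$ over these $\qq$ is $\ll(\log 2EB)^C$. Summing over dyadic ranges gives, uniformly in $E$ and $B$,
\begin{equation}\label{eq:romanoff}
\sum_{\ord_\qq(g^E)>B}\frac{C^{\omega(\qq)}}{\Nm\qq\,\ord_\qq(g^E)}\ll\frac{(\log 2EB)^C}{B}.
\end{equation}

\begin{definition}
Let $E\ge1$ and let $\ww\ne\OO$ be squarefree. Put $\cQ_i=\{\pp\nmid\ww:g_i^E\not\equiv1\bmod\pp\}$. The pair $(E,\ww)$ is \emph{$(C,\varepsilon)$-adapted} if:
\begin{enumerate}
\item every prime factor of $g_1\cdots g_r$ divides $\ww$, and $\sum_{\pp\nmid\ww}\Nm\pp^{-2}\le\varepsilon$;
\item every $\pp\nmid\ww$ lies in some $\cQ_i$;
\item for each $i$, summing over the $\qq\ne\OO$ composed of primes in $\cQ_i$,
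\[ \sum_\qq\frac{C^{\omega(\qq)}}{\Nm\qq\,\ord_\qq(g_i^E)}\le\varepsilon . \]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:adapted}
Let $C\ge1$ and $\varepsilon>0$.
\begin{enumerate}
\item[(a)] There is $w$ such that $(1,\ww)$ is $(C,\varepsilon)$-adapted whenever all primes of norm at most $w$ divide $\ww$.
\item[(b)] For every $\ww_0$ there is a $(C,\varepsilon)$-adapted pair $(E,\ww)$ with $\ww_0\mid\ww$ such that each $g_i^E$ is congruent to $0$ or $1$ modulo each prime factor of $\ww$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:romanoff}, the series in (3) with $E=1$ converges when extended over all $\qq$ coprime to $g_i$. Also $g_1-1$ has finitely many prime factors. This gives (a).

For (b), enlarge $\ww_0$ so that it is proper and satisfies (1), and put $E_0=\varphi(\ww_0)$. For a multiple $E$ of $E_0$, let $\ww$ be the product of the primes that divide $\ww_0$ or divide all of the $g_i^E-1$. All requirements hold except perhaps (3). Put
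\[ F_i(E)=\prod_{\pp\mid g_i^E-1}\Bigl(1+\frac C{\Nm\pp}\Bigr)\ll(\log 2E)^C . \]
For small $\theta>0$ choose a multiple $E$ of $E_0$ maximizing $E^{-\theta}\prod_iF_i(E)$. Comparison with $E_0$ gives $\theta\log E\le rC\log\log(3E)+O(1)$. Hence $\log E\le\theta^{-2}$ if $\theta$ is small.

For $a\ge1$ every ratio $F_i(Ea)/F_i(E)$ is at least $1$, and the product of these ratios is at most $a^\theta$. With $\qq$ as in (3), it follows that
\[ \sum_{\ord_\qq(g_i^E)\mid a}\frac{C^{\omega(\qq)}}{\Nm\qq}\le\frac{F_i(Ea)}{F_i(E)}-1\le a^\theta-1 . \]
Average over $1\le a\le B$. An integer $e\le B$ divides a proportion at least $1/2e$ of these $a$. So the terms of (3) with $\ord_\qq(g_i^E)\le B$ sum to at most $2(B^\theta-1)$. The other terms are bounded by \eqref{eq:romanoff}. With $B=\lceil\theta^{-3C}\rceil$ both bounds tend to $0$ as $\theta\to0$.
\end{proof}

Given an adapted pair, our random difference is
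\begin{equation}\label{eq:u}
u=g_1^{Ea_1}\cdots g_r^{Ea_r},\qquad a_1,\dots,a_r\text{ independent and uniform in }\{1,\dots,\ell\},
\end{equation}
where $\ell=\lfloor c\log N\rfloor$. The constant $c>0$ is chosen so that $u\in U_N$ and $\|u\|\le N^{1/2}$. Thus $u$ is uniform on a set of $\ell^r\gg|U_N|$ elements. In the situation of Lemma \ref{lem:adapted}(b), the class of $u$ modulo $\ww$ is constant.

\begin{lemma}\label{lem:spread}
Let $(E,\ww)$ be $(C,\varepsilon)$-adapted and let $\gamma\ne0$ have all its prime factors dividing $\ww$. Uniformly for $\beta\in\OO_{\le N}$ and for each $i$,
\[ \E\Bigl[1_{\gamma u\ne\beta}\prod_{\pp\in\cQ_i,\ \pp\mid\gamma u-\beta}\Bigl(1+\frac C{\Nm\pp}\Bigr)\Bigr]\le1+\varepsilon+o(1). \]
\end{lemma}

\begin{proof}
A non-zero $\gamma u-\beta$ has $O(\log N)$ prime factors, so those of norm above $(\log N)^2$ contribute a factor $1+o(1)$. Expand the product over the other primes. If $\qq$ is coprime to $\ww$, then, given the exponents other than $a_i$, the condition $\qq\mid\gamma u-\beta$ confines $a_i$ to at most one class modulo $\ord_\qq(g_i^E)$. Its probability is therefore at most $1/\ord_\qq(g_i^E)+1/\ell$. Over $\qq\ne\OO$ the first terms contribute at most $\varepsilon$, and by \eqref{eq:mertens} the second contribute $O((\log\log N)^C/\ell)$.
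\end{proof}

\section{A relative Szemer\'edi theorem}\label{sec:Sz}

This section involves no arithmetic. Fix a non-principal ultrafilter $\mathcal U$ on the positive integers. For each $n$, let $\OO_n$ be an integral domain and let $x,u$ be independent, finitely supported random elements of $\OO_n$. Let $u_1,u_2,\dots$ be independent copies of $u$, independent of $x$. Functions are real-valued sequences indexed by $n$, and we omit the index. Constants do not depend on $n$. We write $\EE$ for the limit along $\mathcal U$ of the expectation.

Let ${}^*\OO$ be the ultraproduct of the $\OO_n$, which is an integral domain. Let $\oo\subset{}^*\OO$ be an infinite subring and $\Gamma\subset{}^*\OO$ an $\oo$-submodule. Elements of $\Gamma$ are evaluated through representing sequences. A \emph{form} is a finite sum $L=\sum\gamma_iu_i$ with $\gamma_i\in\Gamma$. Two forms are distinct if their coefficient vectors are distinct.

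\begin{definition}
A function $\nu\ge0$ is \emph{$t$-pseudorandom} if the following hold for any distinct forms $L_1,\dots,L_s$ with $0\le s\le t$.
\begin{enumerate}
\item[(P1)] $\EE\prod_j\nu(x+L_j)=1$.
\item[(P2)] If $\Psi$ is a function of $x$ and finitely many $u_i$ with $|\Psi|\le\prod_j(1+\nu(x+L_j))$ identically, then $\EE\Psi(x+L,u_1,\dots)=\EE\Psi(x,u_1,\dots)$ for every form $L$.
\end{enumerate}
\end{definition}

An \emph{invariant mean} $\mean$ on $\oo$ is a positive, translation-invariant linear functional on bounded functions with $\mean(1)=1$. We write $\mean_d$ to show the variable. Since $\oo$ is infinite, the values at finitely many $d$ are irrelevant and may be left undefined. Means of bounded functions with values in a Hilbert space are taken weakly.

\begin{theorem}\label{thm:Sz}
Let $f\ge0$ satisfy $\EE f(x)>0$. Suppose that for every $t$ there are a $t$-pseudorandom function $\nu_t$ and a constant $K_t$ with $f\le K_t\nu_t$. Then for all distinct $h_1,\dots,h_k\in\Gamma$ and every invariant mean $\mean$ on $\oo$,
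\[ \mean_d\,\EE\prod_{i=1}^kf(x+dh_iu)>0 . \]
\end{theorem}

For $d\ne0$ the expectation is at most $K_k^k$, so the mean makes sense. We may assume $k\ge2$. The proof takes up the rest of the section.

\subsection{Elimination}\label{sec:elim}

Call $F$ \emph{tame} if $|F|\le K(1+f)$ for a constant $K$. A \emph{monomial} with finite support $S\subset\Gamma$ is a function
\[ \psi(x,u)=\prod_{\gamma\in S}F_\gamma(x+\gamma u) \]
with tame factors $F_\gamma$. Let $\cM_J$ be the linear span of the monomials with $|S|\le J$ and $0\notin S$.

\begin{lemma}\label{lem:elim}
For every $J$ there is $t$ such that, for all $\psi,\psi'\in\cM_J$,
\[ \EE\,(\nu_t(x)-1)\,\psi(x,u_1)\,\psi'(x,u_2)=0 . \]
\end{lemma}

\begin{proof}
Take $t=(2J+1)2^{2^{J+1}}$ and write $\nu=\nu_t$. We may assume that $\psi,\psi'$ are monomials whose factors are bounded in absolute value by $1+\nu$. A \emph{configuration} is a set of at most $t$ distinct forms $L$, each carrying a function $F_L$ of one of three kinds: a \emph{target} $\nu-1$, a \emph{weight} $1+\nu$, or an \emph{unknown} function with $|F_L|\le1+\nu$. Its \emph{value} is $\EE\prod_LF_L(x+L)$. We start with one target, at the zero form, and at most $2J$ unknowns.

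Given a variable $u_i$ and $c\in\Gamma$, define a \emph{move} as follows. Replace $u_i$ by two variables $u_i,u_i'$, and leave the coefficients of all other variables unchanged.
\begin{itemize}
\item A form whose $i$-th coefficient is $c$ receives the coefficients $(c,c)$ and becomes a weight.
\item A form whose $i$-th coefficient is $l\ne c$ has two \emph{descendants}, with coefficients $(l,c)$ and $(c,l)$. Both carry the same function as before.
\end{itemize}
The new forms are distinct, and there are at most twice as many of them. If $V$ and $V'$ are the old and new values, then
\begin{equation}\label{eq:move}
V^2\le2^tV'.
\end{equation}
Indeed, translate $x$ by $-cu_i$ using (P2). The factors with coefficient $c$ no longer involve $u_i$, and their product is bounded by the corresponding product $W$ of weights. If $Q$ is the product of the other factors, then Cauchy--Schwarz gives $V^2\le\EE W\cdot\EE[W(\E_{u_i}Q)^2]$. Here $\EE W\le2^t$ by (P1). Expanding the square and translating $x$ by $c(u_i+u_i')$ turns the last expectation into $V'$.

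\emph{Claim.} Let $\Lambda\subset\Gamma$ be finite, and fix a target whose $i$-th coefficient is not in $\Lambda$. There are $2^{|\Lambda|}-1$ moves, made on $u_i$ and the variables arising from it, after which this target has a descendant, while no unknown whose $i$-th coefficient was in $\Lambda$ has one.

We use induction on $|\Lambda|$. Pick $c\in\Lambda$, put $\Lambda'=\Lambda\setminus\{c\}$, and make the move with $u_i$ and $c$. Each surviving descendant of the unknowns in question has coefficients $(l,c)$ or $(c,l)$ with $l\in\Lambda'$. The target has a descendant with coefficients $(l_0,c)$, and neither entry lies in $\Lambda'$. Apply the inductive hypothesis to $u_i$ and $\Lambda'$. This removes the unknowns of type $(l,c)$. It multiplies those of type $(c,l)$, but does not alter any coefficient of $u_i'$. So we can apply the inductive hypothesis again, to $u_i'$ and $\Lambda'$, and remove them too. The claim follows.

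Apply the claim to $u_1$ and the support of $\psi$, and then to $u_2$ and the support of $\psi'$. This takes fewer than $2^{J+1}$ moves, so there are never more than $t$ forms. The final configuration consists of weights and at least one target. Expanding by (P1) shows that its value is $0$. By \eqref{eq:move} the initial value is $0$.
\end{proof}

\subsection{The dense model}\label{sec:model}

We first make the Furstenberg correspondence. Let $\cB$ be the algebra of uniformly bounded functions. Let
\[ \Omega=\prod_{(F,\gamma)\in\cB\times\Gamma}\bigl[-\|F\|_\infty,\|F\|_\infty\bigr], \]
with its Baire $\sigma$-algebra, and let $\mu$ be the weak limit along $\mathcal U$ of the laws of $(F(x+\gamma u))_{F,\gamma}$. By (P2), $\mu$ is invariant under the shift action $T^\gamma$ of $\Gamma$. The algebra $\cA$ of polynomials in the coordinates is dense in $C(\Omega)$. Each $\xi\in\cA$ determines a linear combination $\xi(x,u)$ of monomials with bounded factors, and $\int\xi\,d\mu=\EE\xi(x,u)$. Let $\cA_J\subset\cA$ be spanned by the products of coordinates that involve at most $J$ values of $\gamma$, all non-zero.

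Identify $F\in\cB$ with the coordinate $(F,0)$. Let $\cF$ be the $\sigma$-algebra generated by these coordinates. Then $\cB$ is dense in $H=L^2(\cF)$, and $\|F\|_2^2=\EE F(x)^2$.

For $\psi\in\cM_J$ put $\bar\psi(x)=\E_u\psi(x,u)$. If $\psi$ is a monomial with support $S$ and $\nu=\nu_{2J}$, then
\[ |\bar\psi(x)|\le K\,\E_u\prod_{\gamma\in S}\bigl(1+\nu(x+\gamma u)\bigr), \]
where $K$ depends only on $J$ and the tameness constants. By (P1), applied to the distinct forms $\gamma u_1$ and $\gamma u_2$, the last average differs from $2^{|S|}$ by a function whose mean square tends to $0$ along $\mathcal U$. So $\bar\psi$ agrees in mean square with an element of $\cB$ bounded by $2^JK$. We may thus regard $\bar\psi$ as an element of $H$, and $\langle F,\bar\psi\rangle=\EE F(x)\psi(x,u)$ for $F\in\cB$.

\begin{lemma}\label{lem:riesz}
For every $J$ there is $G_J\in H$ such that $\EE f(x)\psi(x,u)=\langle G_J,\bar\psi\rangle$ for all $\psi\in\cM_J$. In particular, $\EE f(x)\xi(x,u)=\int G_J\xi\,d\mu$ for $\xi\in\cA_J$.
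\end{lemma}

\begin{proof}
With $t$ as in Lemma \ref{lem:elim},
\[ \bigl(\EE f\bar\psi\bigr)^2\le\EE f\cdot\EE f\bar\psi^2\le K_t^2\,\EE\nu_t\bar\psi^2=K_t^2\|\bar\psi\|_2^2 . \]
Apply the Riesz representation theorem. The last assertion holds because $\int F\xi\,d\mu=\langle F,\bar\xi\rangle$ for $F\in\cB$, and hence for $F\in H$.
\end{proof}

The $G_J$ may change sign, and their norms may grow with $J$. We now extract a part that does not depend on $J$, using seminorms of the kind considered by Host \cite{Host}. List the differences $h_j-h_i$, $i\ne j$, as $v_1,\dots,v_s$, where $s=k(k-1)$. For finite non-empty $\Phi\subset\oo$, $0\le j\le s$ and $\xi\in L^1(\mu)$, put
\[ \|\xi\|_{j,\Phi}=\sup\Bigl|\E_{a\in\Phi^j}\int T^{a_1v_1+\dots+a_jv_j}\xi\cdot\prod_{i=1}^jb_{i,a}\,d\mu\Bigr| . \]
The supremum is over measurable $b_{i,a}\colon\Omega\to[-1,1]$ such that $b_{i,a}$ does not depend on $a_i$. Thus $\|\xi\|_{0,\Phi}=|\int\xi\,d\mu|$ and $\|\xi\|_{j,\Phi}\le\|\xi\|_1$. Applying Cauchy--Schwarz to remove $b_{j+1,a}$ gives, for $\xi\in L^2(\mu)$,
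\begin{equation}\label{eq:cut}
\|\xi\|_{j+1,\Phi}^2\le\E_{a,a'\in\Phi}\bigl\|\xi\cdot T^{(a'-a)v_{j+1}}\xi\bigr\|_{j,\Phi}.
\end{equation}
Put $J_0=2^s$.

\begin{lemma}\label{lem:cut}
If $G\in H$ is orthogonal to $\cA_{J_0}$, then $\|G\|_{s,\Phi}\to0$ as $|\Phi|\to\infty$.
\end{lemma}

\begin{proof}
Let $d_1,\dots,d_s$ be independent, each the difference of two independent uniform elements of $\Phi$. Let $\epsilon$ run over the non-zero vectors in $\{0,1\}^{\{j+1,\dots,s\}}$, and put $\gamma_\epsilon=\sum_i\epsilon_id_iv_i$. We show by induction on $j$ that, for all $F_\epsilon\in\cB$,
\begin{equation}\label{eq:hybrid}
\E_d\Bigl\|G\prod_\epsilon T^{\gamma_\epsilon}F_\epsilon\Bigr\|_{j,\Phi}\longrightarrow0\qquad(|\Phi|\to\infty).
\end{equation}
The case $j=s$ is the lemma.

For $j=0$ the expression vanishes unless some $\gamma_\epsilon$ is $0$. Since ${}^*\OO$ is a domain, this has probability at most $2^s/|\Phi|$.

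To pass from $j$ to $j+1$, apply \eqref{eq:cut}. The right side contains $G$ and one translate $T^{d_{j+1}v_{j+1}}G$. Replace $G$ in that translate by some $F\in\cB$. The result has the shape \eqref{eq:hybrid} for $j$, so it tends to $0$. The error is at most $\|G\|_2\|G-F\|_2\prod_\epsilon\|F_\epsilon\|_\infty^2$, uniformly in $\Phi$. It can be made arbitrarily small because $G\in H$.
\end{proof}

For $1\le i\le k$ and $\xi_j\in\cA$ $(j\ne i)$, define the \emph{dual function}
\[ \mathsf D_i(\xi)=\mean_d\prod_{j\ne i}T^{d(h_j-h_i)}\xi_j\in L^\infty(\mu). \]
Let $\cZ_0$ be the algebra generated by all dual functions, and let $\cZ$ be the $\sigma$-algebra they generate.

\begin{lemma}\label{lem:dual}
\begin{enumerate}
\item If $G\in L^2(\mu)$ and $\|G\|_{s,\Phi}\to0$ as $|\Phi|\to\infty$, then $G$ is orthogonal to $\cZ_0$.
\item Each element of $\cZ_0$ is the $L^2$ limit of a uniformly bounded sequence in $\cA_J$, for some $J$.
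\end{enumerate}
\end{lemma}

\begin{proof}
(1) Index the coordinates of $a\in\Phi^s$ as $a_{ij}$, and put $a\cdot v=\sum_{i\ne j}a_{ij}(h_j-h_i)$. By invariance of the mean,
\[ T^{a\cdot v}\mathsf D_i(\xi)=\mean_d\prod_{j\ne i}T^{a\cdot v+(d-\sum_la_{il})(h_j-h_i)}\xi_j . \]
The $j$-th factor does not depend on $a_{ij}$. Now let $\zeta$ be a product of dual functions, with all the $\xi_j$ bounded by $1$. Then $T^{a\cdot v}\zeta$ is an iterated mean of products $\prod_{i=1}^sb_{i,a}$ of the kind allowed in $\|\cdot\|_{s,\Phi}$. Hence
\[ |\langle G,\zeta\rangle|=\bigl|\E_a\langle T^{a\cdot v}G,T^{a\cdot v}\zeta\rangle\bigr|\le\|G\|_{s,\Phi} \]
for every $\Phi$.

(2) For some $J$ and all but finitely many $d$, the product in the definition of $\mathsf D_i(\xi)$ lies in $\cA_J$. By the Hahn--Banach theorem, $\mathsf D_i(\xi)$ is in the norm closure of the convex hull of these products. The assertion passes to sums and products, since $\cA_J\cA_{J'}\subset\cA_{J+J'}$.
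\end{proof}

\begin{proposition}\label{prop:model}
The function $g=\E(G_J\mid\cZ)$ is the same for all $J\ge J_0$. It satisfies $g\ge0$ and $\int g\,d\mu=\EE f>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:riesz}, $G_J-G_{J_0}$ is orthogonal to $\cA_{J_0}$. By Lemmas \ref{lem:cut} and \ref{lem:dual}(1) it is orthogonal to $\cZ_0$, which is dense in $L^2(\cZ)$. This proves the first assertion. Taking $\xi=1$ in Lemma \ref{lem:riesz} gives the value of the integral.

Let $\zeta\in\cZ_0$, and choose $J\ge J_0$ and $\xi_m\in\cA_J$ converging to $\zeta$ as in Lemma \ref{lem:dual}(2). Then $\xi_m^2\in\cA_{2J}$ and $\xi_m^2\to\zeta^2$ in $L^2$. Therefore
\[ \int g\zeta^2\,d\mu=\lim_m\int G_{2J}\,\xi_m^2\,d\mu=\lim_m\EE f(x)\xi_m(x,u)^2\ge0 . \]
Every indicator function of a set in $\cZ$ is an $L^2$ limit of such squares $\zeta^2$. So $g\ge0$.
\end{proof}

\subsection{Counting}\label{sec:count}

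Let $\lambda$ be the probability measure on $\Omega^k$ with
\begin{equation}\label{eq:lambda}
\int\xi_1\otimes\dots\otimes\xi_k\,d\lambda=\mean_d\int\prod_iT^{dh_i}\xi_i\,d\mu
\end{equation}
for continuous $\xi_i$. All its marginals equal $\mu$. By approximation, \eqref{eq:lambda} holds for bounded measurable $\xi_i$.

\begin{proposition}\label{prop:count}
We have $\mean_d\EE\prod_if(x+dh_iu)=\int g^{\otimes k}\,d\lambda$.
\end{proposition}

\begin{proof}
For $\xi_1,\dots,\xi_j\in\cA$ and $d\ne0$ put
\[ \Lambda_d(\xi_1,\dots,\xi_j)=\EE\prod_{i\le j}\xi_i(x+dh_iu,u)\prod_{i>j}f(x+dh_iu). \]
We prove by descending induction on $j$ that
\begin{equation}\label{eq:induct}
\mean_d\Lambda_d(\xi_1,\dots,\xi_j)=\int\xi_1\otimes\dots\otimes\xi_j\otimes g^{\otimes(k-j)}\,d\lambda,
\end{equation}
the integrand being integrable. The case $j=k$ is \eqref{eq:lambda}, and the case $j=0$ is the proposition.

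Assume \eqref{eq:induct} for $j$, and fix $\xi_1,\dots,\xi_{j-1}$. By linearity we may take them non-negative. Put
\[ \psi_d(x,u)=\prod_{i<j}\xi_i\bigl(x+d(h_i-h_j)u,u\bigr)\prod_{i>j}f\bigl(x+d(h_i-h_j)u\bigr). \]
There is $J\ge J_0$ such that, outside a finite set of $d$, we have $\psi_d\in\cM_J$ and $\bar\psi_d$ is bounded in $H$. Let $\phi=\mean_d\bar\psi_d\in H$. By (P2) and Lemma \ref{lem:riesz}, for $F\in\cB$,
\[ \mean_d\Lambda_d(\xi_1,\dots,\xi_{j-1},F)=\langle F,\phi\rangle,\qquad\mean_d\Lambda_d(\xi_1,\dots,\xi_{j-1})=\langle G_J,\phi\rangle . \]

Let $Y\in L^1(\mu)$ be the conditional expectation under $\lambda$, given the $j$-th coordinate, of
\[ \xi_1\otimes\dots\otimes\xi_{j-1}\otimes1\otimes g^{\otimes(k-j)} . \]
Then $Y\ge0$. Moreover $Y$ is $\cZ$-measurable. Indeed, if all factors were in $\cA$, it would be a dual function $\mathsf D_j$; bounded factors follow by approximation, and $g$ by monotone convergence.

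The inductive hypothesis says that $\langle F,\phi\rangle=\int FY\,d\mu$ for $F\in\cB$. So $\E(Y\mid\cF)=\phi$. Put $Y_m=\min(Y,m)$. Then $\E(Y_m\mid\cF)$ increases to $\phi$, and hence converges to it in $L^2$. By Proposition \ref{prop:model} and monotone convergence,
\[ \langle G_J,\phi\rangle=\lim_m\int G_JY_m\,d\mu=\lim_m\int gY_m\,d\mu=\int gY\,d\mu . \]
This is \eqref{eq:induct} for $j-1$, integrability included.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sz}]
Choose $c>0$ such that $B=\{g\ge c\}$ has measure $\beta>0$. Put $\rho(d)=\int\prod_iT^{dh_i}1_B\,d\mu$. By Proposition \ref{prop:count} and \eqref{eq:lambda}, it suffices to show that $\mean(\rho)>0$.

By the density Hales--Jewett theorem \cite{FK}, there is $m$ such that every subset of $\{1,\dots,k\}^m$ of density at least $\beta/2$ contains a combinatorial line. Let $c_1,\dots,c_m\in\oo$. On a subset of $\Omega$ of measure at least $\beta/2$, the words $w$ with $T^{c_1h_{w_1}+\dots+c_mh_{w_m}}1_B=1$ have density at least $\beta/2$, and so contain a line. A line whose set of variable positions is $I\ne\varnothing$ is contained in this set of words with probability $\rho(\sum_{l\in I}c_l)$. Thus
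\[ \sum_{\text{lines}}\rho\Bigl(\sum_{l\in I}c_l\Bigr)\ge\frac\beta2 . \]
Apply $\mean$ in each of $c_1,\dots,c_m$. By invariance every term becomes $\mean(\rho)$. There are at most $(k+1)^m$ lines, so $\mean(\rho)\ge\beta/(2(k+1)^m)$.
\end{proof}

\section{The sieve weights}\label{sec:sieve}

Fix an affine curve $\OO$ and a proper squarefree ideal $\ww$. Let $\kappa>0$ be the residue at $1$ of the zeta function of $\OO$. The function $\zeta_\ww(s)=\prod_{\pp\nmid\ww}(1-\Nm\pp^{-s})^{-1}$ has residue $\kappa_\ww=\kappa\varphi(\ww)/\Nm\ww$ there. Fix once and for all a smooth real function $\chi$ supported in $[-1,1]$ with $\chi(0)=1$, and put $c_\chi=\int_0^\infty\chi'(y)^2\,dy>0$. For $t\ge1$ let $R=X^{1/5t}$ and, with $\mu$ now the M\"obius function,
\begin{equation}\label{eq:nu}
\nu_t(\alpha)=\frac{\kappa_\ww\log R}{c_\chi}\Biggl(\sum_{\dd\mid\alpha,\ (\dd,\ww)=1}\mu(\dd)\,\chi\Bigl(\frac{\log\Nm\dd}{\log R}\Bigr)\Biggr)^2 .
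\end{equation}
In this section $x$ is uniform in $\OO_{\le N}\cap(b+\ww)$, where $b\in\OO$ is arbitrary.

\begin{proposition}[of Goldston--Y\i ld\i r\i m type]\label{prop:GY}
Let $s\le t$. Uniformly in $b$ and $m_1,\dots,m_s\in\OO$,
\begin{equation}\label{eq:crude}
\E\prod_j\nu_t(x+m_j)\ll(\log N)^{t+4^t}.
\end{equation}
There is $C_t\ge1$, depending only on $t$, such that if $\Delta=\prod_{j<j'}(m_j-m_{j'})\ne0$, then, with the same uniformity,
\begin{equation}\label{eq:GY}
\Bigl|\E\prod_j\nu_t(x+m_j)-1\Bigr|\le C_t(\Theta-1)+o(1),\qquad
\Theta=\prod_{\pp\nmid\ww}\Bigl(1+\frac{C_t}{\Nm\pp^2}\Bigr)\prod_{\pp\nmid\ww,\ \pp\mid\Delta}\Bigl(1+\frac{C_t}{\Nm\pp}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Expand the squares, obtaining a sum over ideals $\dd_j,\dd_j'$ of norm at most $R$. Their least common multiple $\qq$ has norm at most $X^{2/5}$. By Riemann--Roch, the group $\OO_{\le N}$ surjects onto $\OO/\qq\ww$ for large $N$, so $x$ is exactly uniform modulo $\qq$. The probability that $\dd_j$ and $\dd_j'$ divide $x+m_j$ for all $j$ is therefore a product of local probabilities, and is at most $1/\Nm\qq$. At most $4^{s\omega(\qq)}$ tuples have a given $\qq$. Since $\prod_{\Nm\pp\le R}(1+4^s/\Nm\pp)\ll(\log N)^{4^s}$, we get \eqref{eq:crude}.

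Write $e^y\chi(y)=\int\psi(\xi)e^{-i\xi y}\,d\xi$ with $\psi$ rapidly decreasing. Then
\[ \chi\Bigl(\frac{\log\Nm\dd}{\log R}\Bigr)=\int\psi(\xi)\,\Nm\dd^{-z}\,d\xi,\qquad z=\frac{1+i\xi}{\log R}. \]
Substituting, the expectation becomes
\[ \Bigl(\frac{\kappa_\ww\log R}{c_\chi}\Bigr)^s\int\prod_{\pp\nmid\ww}E_\pp\cdot\prod_j\psi(\xi_j)\psi(\xi_j')\,d\xi_j\,d\xi_j', \]
where
\[ E_\pp=1+\frac1{\Nm\pp}\sum_I\prod_{j\in I}\bigl(\Nm\pp^{-z_j-z_j'}-\Nm\pp^{-z_j}-\Nm\pp^{-z_j'}\bigr) \]
and $I$ runs over the non-empty sets of indices on which $m_j$ is constant modulo $\pp$. Compare this with
\[ E_\pp^0=\prod_j\frac{(1-\Nm\pp^{-1-z_j})(1-\Nm\pp^{-1-z_j'})}{1-\Nm\pp^{-1-z_j-z_j'}} . \]
We have $E_\pp/E_\pp^0=1+O_t(1/\Nm\pp)$ always. If $\pp\nmid\Delta$, only singletons $I$ occur, and the ratio is $1+O_t(\Nm\pp^{-2})$. Hence $|\prod E_\pp/\prod E_\pp^0-1|\le\Theta-1$ for a suitable $C_t$.

Finally, $(\kappa_\ww\log R)^s\prod E_\pp^0=\prod_jZ(\xi_j,\xi_j')$, where
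\[ Z(\xi,\xi')=\frac{\kappa_\ww\log R\cdot\zeta_\ww(1+z+z')}{\zeta_\ww(1+z)\,\zeta_\ww(1+z')} . \]
The Euler product gives $Z\ll(\log R)^4$ everywhere. For $|\xi|,|\xi'|\le\sqrt{\log R}$, the simple pole at $1$ gives
\[ Z=(1+o(1))\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'} . \]
The integral of this fraction against $\psi(\xi)\psi(\xi')$ is $c_\chi$, as one sees by substituting the Fourier representation of $\chi'$ into $\int_0^\infty\chi'^2$. By the rapid decay of $\psi$, it follows that $\iint\psi\psi Z=c_\chi+o(1)$, and that $\iint|\psi\psi Z|$ is at most an absolute constant for large $N$. This proves \eqref{eq:GY}, after enlarging $C_t$.
\end{proof}

\begin{proposition}\label{prop:LF}
Let $r>t+4^t$, $0<\varepsilon\le1$ and $C\ge(1+C_t)^{t^2r}$. Let $(E,\ww)$ be $(C,\varepsilon)$-adapted and let $u_1,u_2,\dots$ be independent copies of \eqref{eq:u}. Let $L_1,\dots,L_s$, $s\le t$, be distinct linear forms in the $u_l$ over $\OO$. Suppose that every non-zero coefficient of every $L_j-L_{j'}$ has all its prime factors dividing $\ww$. Then, for $N$ large and all $b$,
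\[ \E\prod_j\nu_t(x+L_j)=1+O_t(\varepsilon). \]
\end{proposition}

\begin{proof}
For $j\ne j'$, condition on all variables except one, say $u_l$, that occurs in $L_j-L_{j'}$. The difference is then $\gamma u_l-\beta$, as in Lemma \ref{lem:spread}. It vanishes with probability at most $\ell^{-r}$. By \eqref{eq:crude}, the event $\Delta=0$ contributes $o(1)$.

Off this event, conditions (1) and (2) of adaptedness give
\[ \Theta\le e^{C_t\varepsilon}\prod_{j<j'}\prod_{i=1}^r\ \prod_{\pp\in\cQ_i,\ \pp\mid L_j-L_{j'}}\Bigl(1+\frac{C_t}{\Nm\pp}\Bigr). \]
There are at most $t^2r$ triples $(j,j',i)$, and $(1+C_t/\Nm\pp)^{t^2r}\le1+C/\Nm\pp$. H\"older's inequality and Lemma \ref{lem:spread} yield
\[ \E[1_{\Delta\ne0}\Theta]\le e^{C_t\varepsilon}(1+\varepsilon+o(1)). \]
Now use \eqref{eq:GY}.
\end{proof}

\section{Chebotarev and the end of the proof}\label{sec:end}

\subsection{Prime elements}

\begin{lemma}\label{lem:PNT}
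Fix a proper squarefree ideal $\ww$ and $b$ coprime to it. The number of prime elements $\pi\in\OO_{\le N}$ with $\pi\equiv b\bmod\ww$ is $(1+o(1))X/(\kappa\varphi(\ww)\log X)$. Only $o(X/\log X)$ prime elements of $\OO_{\le N}$ have norm at most $X^{1/2}$.
\end{lemma}

\begin{proof}
Let $\mathsf h$ and $\mathsf g$ be the class number and genus of the complete curve. Write $\OO_{\le N}=L(D_N)$ with $D_N$ supported on $\Sigma$, so that $X=q^{\deg D_N+1-\mathsf g}$. A prime element in this space has divisor $\pp-D'$, where $D'\le D_N$ is supported on $\Sigma$.

Fix $D'$, of degree $m$. The prime elements $\pi\equiv b$ with this $D'$ correspond bijectively to the primes $\pp$ in one ray class modulo $\ww$ of degree $m$. The degree zero part of the ray class group has order $\mathsf h\varphi(\ww)/(q-1)$. By the Chebotarev theorem \cite[Chapter 9]{Ros}, the number of these primes is
\[ \frac{(q-1)q^m}{m\,\mathsf h\,\varphi(\ww)}+O(q^{m/2}). \]
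Summing over $D'$ gives $1+o(1)$ times the main term for $D'=D_N$, multiplied by $\prod_{v\in\Sigma}(1-q^{-\deg v})^{-1}$. The first assertion follows from
\[ \kappa=\frac{\mathsf h\,q^{1-\mathsf g}}{(q-1)\log q}\prod_{v\in\Sigma}(1-q^{-\deg v}). \]
For the second, there are $O((\log N)^{|\Sigma|})$ relevant divisors $D'$ and $O(X^{1/2})$ primes $\pp$ of norm at most $X^{1/2}$.
\end{proof}

For a set $A$ of prime elements, put
\begin{equation}\label{eq:f}
f_A(\alpha)=\kappa_\ww\log X\cdot1_{\alpha\in A,\ \Nm\alpha>X^{1/2}} .
\end{equation}
On the support of $f_A$, only $\dd=\OO$ contributes to \eqref{eq:nu}. Hence
\begin{equation}\label{eq:major}
f_A\le5t\,c_\chi\,\nu_t\qquad\text{for every }t\ge1 .
\end{equation}
If $A$ contains all prime elements, Lemma \ref{lem:PNT} shows that $f_A$ has mean $1+o(1)$ on each class in $\OO_{\le N}$ coprime to $\ww$. Neither this mean nor the constant in \eqref{eq:major} depends on the curve. That is why $r$ will depend on $k$ alone.

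\subsection{Proof of the main result}

Let $\cR=\Z[T,H_1,\dots,H_k]$, and let $\cR_1\subset\cR_2\subset\cdots$ be finite sets containing $1$ whose union is $\cR$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $n$ choose a finite set $\Xi_n\subset\cR$ with at least two elements such that
\begin{equation}\label{eq:folner}
|\Xi_n\,\triangle\,(\Xi_n+Q)|\le|\Xi_n|/n
\end{equation}
whenever $Q$ is a sum of at most $n$ elements of $\cR_n$. Put
\[ W_n(T)=\prod_{m=2}^{|\Xi_n|}(T^m-T),\qquad\cD_n=\{W_nP:P\in\cR_n\cap\Z[T]\text{ monic}\}. \]
Suppose that, for every $n$, the theorem fails with $r=n$ and $\cD=\cD_n$. We then have a curve $\O_n:=\OO$ and elements $\tau,g_i,h_i$, all depending on $n$, such that the count in the theorem is $o(|U_N|X/(\log N)^k)$ along a sequence of $N$.

\emph{Step 1: the random variables.} For $Q\in\cR$ put $\iota(Q)=W_n(\tau)Q(\tau,h_1,\dots,h_k)$. Note that $W_n(\tau)$ is non-zero and is divisible by every prime of norm at most $|\Xi_n|$. Let $\ww_0$ be the product of the primes dividing the non-zero elements $\iota(Q-Q')$ with $Q,Q'\in\cR_n$. Choose $(E,\ww)$ by Lemma \ref{lem:adapted}(b), with $\varepsilon=1/n$ and with $C$ large enough for Proposition \ref{prop:LF} to apply to every $t$ with $t+4^t<n$. Let $u$ be as in \eqref{eq:u}, and let $u_*$ be its constant class modulo $\ww$.

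Choose $b$ so that $b+\iota(Q)u_*$ is coprime to $\ww$ for all $Q\in\Xi_n$. At a prime of norm at most $|\Xi_n|$ we can take $b\equiv1$, and at any other prime there are more residue classes than forbidden ones. Define $x$ by first choosing $Q\in\Xi_n$ uniformly, and then choosing $x$ uniformly in
\[ \OO_{\le N}\cap\bigl(b+\iota(Q)u_*+\ww\bigr). \]
Let $f=f_A$, where $A$ is the set of all prime elements.

\emph{Step 2: the choice of $N$.} Take $N$ in the above sequence so large that the following hold.
\begin{enumerate}
\item[(i)] $\E f(x)\ge1/2$.
\item[(ii)] All forms in $u_1,\dots,u_n$ with coefficients in $\iota(\cR_n)$ take values in $\OO_{\le N}$. The conclusion of Proposition \ref{prop:LF} holds for any $s\le t$ distinct such forms, whenever $t+4^t<n$.
\item[(iii)] $\E\prod_if(x+P(\tau)uh_i)\le1/n$ for all $P\in\cD_n$.
\end{enumerate}
Condition (iii) can be met because each value of $(x,u)$ has probability $\ll1/(X|U_N|)$, while $f\ll\log N$ and $X^{1/2}\ge N^{1/3}$ for large $N$.

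\emph{Step 3: passage to the limit.} Now let $n$ vary. In the ultraproduct of the curves, let $W$ be the class of $(W_n(\tau))$, and put
\[ \oo=\Z[\tau],\qquad\Gamma=W\cdot\Z[\tau,h_1,\dots,h_k]. \]
A fixed monic $P$ has $W_nP\in\cD_n$ for large $n$, so $P(\tau)\ne0$. Thus the powers of $\tau$ are distinct and $\oo$ is infinite. Each element of $\Gamma$ is represented by $(\iota(Q))_n$ for a fixed $Q\in\cR$.

We check that $\nu_t$ is $t$-pseudorandom. Property (P1) follows from (ii), by conditioning on the class of $x$ modulo $\ww$. For (P2), let $L=\sum_l\iota(Q_l)u_l$. Its values lie in the group $\OO_{\le N}$ and are congruent to $\iota(\sum Q_l)u_*$ modulo $\ww$. So, given the $u_l$, the variable $x+L$ is distributed as $x$ would be if $\Xi_n$ were replaced by $\Xi_n+\sum Q_l$. By (ii), the expectation of $\prod_j(1+\nu_t(x+L_j))$ is $O_t(1)$ on every class modulo $\ww$. By \eqref{eq:folner}, the two expectations in (P2) differ by $O_t(1/n)$.

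Every finite subset of $\Z[T]$ has a translate consisting of monic polynomials. Taking a limit of averages over translated F\o lner sets, we obtain an invariant mean on $\oo$ that gives mass $1$ to the elements $P(\tau)$ with $P$ monic. In view of (i) and \eqref{eq:major}, Theorem \ref{thm:Sz} applies to this mean and to $Wh_1,\dots,Wh_k$. It produces a monic $P$ with
\[ \EE\prod_if\bigl(x+WP(\tau)h_iu\bigr)>0 . \]
Since $W_nP\in\cD_n$ for all large $n$, this contradicts (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Suppose that the theorem fails with $r=n$ for every $n$, and take counterexamples. Choose $C$ and $\varepsilon=1/n$ as before, and $w$ by Lemma \ref{lem:adapted}(a). Every non-zero prime ideal meets $\F_p[\tau]$ non-trivially, because its residue field is finite. So we can choose a non-zero $W\in\F_p[\tau]$ divisible by all primes of norm at most $w$, and by all primes dividing the non-zero elements $(Q-Q')(\tau,h_1,\dots,h_k)$ with $Q,Q'\in\cR_n$. Let $\ww$ be the radical of $W$, let $E=1$, and put $\iota(Q)=WQ(\tau,h_1,\dots,h_k)$.

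Let $f=f_A$. By Lemma \ref{lem:PNT} and the pigeonhole principle, there are arbitrarily large $N$ for which $f$ has mean at least $\delta/2$ on some class $\OO_{\le N}\cap(b+\ww)$. Let $x$ be uniform in that class. By assumption, each non-zero $d\in\F_p[\tau]$ admits only finitely many $x$ as in the theorem. So we can take $N$ so large that (ii) holds, and that
\[ \E\prod_if\bigl(x+WP(\tau)uh_i\bigr)\le1/n\qquad\text{for all }P\in\cR_n\cap\Z[T]\text{ with }P(\tau)\ne0 . \]
Define $\oo$ and $\Gamma$ as in Step 3. The ring $\oo$ is infinite because each $\tau$ is non-constant. Property (P1) holds as before. Property (P2) holds because the forms take values in $\OO_{\le N}\cap\ww$, so that translation preserves the law of $x$. Theorem \ref{thm:Sz} now gives a non-zero $P(\tau)\in\oo$ for which the limit of the displayed expectation is positive. This is a contradiction.
\end{proof}

\subsection{Division by the unit}

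\begin{proof}[Proof of Corollary \ref{cor:fixed}]
Apply Theorem \ref{thm:main} with $\tau$ non-constant and with independent units $g_i$. Some $P\in\cD$ occurs for arbitrarily large $N$; put $d=P(\tau)$. For each solution, $x/u+dS$ consists of prime elements of norm at least $N^{1/3}$. These norms are unbounded, so there are infinitely many translates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tuples}]
Put $D=\prod_{P\in\cD}P$. If $D(\tau)$ is a unit, so is each $P(\tau)$. Apply Theorem \ref{thm:main} with independent units $g_i$, and put $\alpha=x/(P(\tau)u)$. The $\alpha+h_i$ are prime elements of norm at least $N^{1/3}$. For large $N$ no such prime divides a difference $h_i-h_j$ with $i\ne j$, so they are pairwise non-associate. Again there are infinitely many $\alpha$.

For (1), take any non-constant $\tau$, and remove the zeros of $D(\tau)$ together with $r$ further points. The hypotheses then hold on every smaller non-empty open subset. For (2), take $\tau\in\F_q$ with $D(\tau)\ne0$.
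\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Let $m=\max(r,\deg D)$. Apply Theorem \ref{thm:main} to $\F_q[t]$ with $\tau=t$, taking $g_i$ irreducible of degree $i$. The polynomial $P(t)u$ has no irreducible factor of degree greater than $m$. For large $N$ it is coprime to $x$, since a common factor would divide the irreducible polynomial $x+P(t)uh_1$, whose degree exceeds $m$. The degrees of these irreducible polynomials are unbounded, so we obtain infinitely many pairs $(x,P(t)u)$.
\end{proof}

\end{document}
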